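\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thh}{Theorem}[section]
\newtheorem{df}[thh]{Definition}
\newtheorem{lem}[thh]{Lemma}
\newtheorem{cor}[thh]{Corollary}
\newtheorem{prop}[thh]{Proposition}

\newcommand{\dem}{\noindent{\em Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}
\newcommand{\der}{\partial}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\QB}{\overline{\mathbb Q}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OX}{\mathcal O_X}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Metric and arithmetic density of leaves\\ in their minimal invariant varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an algebraic foliation of rank $r$ on an irreducible affine variety. By a theorem of
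Bonnet, its very generic leaves are Zariski dense in the fibres of a rational map. Let $p$ be the
dimension of these fibres. We strengthen this theorem in two ways. First we measure the density.
If the foliation is defined over $\QB$ and $x$ avoids a set of Hausdorff codimension two, a
polynomial of degree $d$ bounded by $1$ on a piece of the leaf of $x$ is bounded by
$\exp(O(d^{p-r+1}\log d))$ on compact parts of the fibre. Second we extend the theorem to the
specializations of the foliation in all characteristics. Up to degree $d$, it holds outside the
zeros of one polynomial with integer coefficients, of degree $O(d^{p-r+1})$ and logarithmic
height $O(d^{p-r+1}\log d)$. An example shows that these three bounds are optimal for all $p>r$.
\end{abstract}

\section{Introduction}

Let $X\subseteq\CC^N$ be an irreducible affine variety of dimension $n$, with coordinates
$u_1,\dots,u_N$. Let $\FF$ be an algebraic foliation on $X$, that is, a set of derivations of
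$\OX$ closed under the bracket. We fix polynomial vector fields $\der_1,\dots,\der_s$ on $\CC^N$
whose restrictions generate the same $\OX$-module as $\FF$, and we denote by $r\geq1$ their
generic rank on $X$. The minimal invariant variety $V(\FF,x)$ of a point $x$ is the Zariski
closure of its leaf, and $n_\FF(x)$ is its dimension. A property holds for very generic $x$ if it
holds outside countably many proper subvarieties. Extending a result of Gomez-Mont \cite{G-M} on
foliations with algebraic leaves, Bonnet proved the following (see \cite[Theorems 1.3 and 1.4]{Bo}).

\begin{thh}\label{bonnet}
Let $p$ be the maximum of $n_\FF$. There is a dominant rational map $F$ from $X$ to a variety of
dimension $n-p$ such that, for very generic $x$, the variety $V(\FF,x)$ has dimension $p$ and is
the closure of the fibre of $F$ through $x$.
\end{thh}

Thus a polynomial which vanishes on a very generic leaf vanishes on a whole fibre. In this paper
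we ask what happens when the polynomial is only small on the leaf, or only vanishes on it modulo a
prime. Both answers are expressed through the contact order of \cite{Bo}. For a word
$I=(i_1,\dots,i_j)$, put $|I|=j$ and $\der_I=\der_{i_1}\circ\dots\circ\der_{i_j}$. The contact
order of a polynomial $f$ at $x$ is
$$
\ord_x(f)=\inf\{|I|,\ \der_If(x)\neq0\}.
$$
A {\em plaque} at $x$ is the image of the closed unit polydisc under a holomorphic chart of the
leaf, centred at $x$ and defined on a larger polydisc. We write $\|f\|_K$ for the maximum of $|f|$
on a compact set $K$.

\begin{df}
We denote by $\nu_x(d)$ the largest finite value of $\ord_x$ on polynomials of degree $\leq d$.
Given a plaque $\Lambda$ at $x$ and a compact neighbourhood $\Omega$ of $x$ in $V(\FF,x)$, we set
$$
M_x(d)=\sup\{\|f\|_\Omega,\ \deg f\leq d,\ \|f\|_\Lambda\leq1\}.
$$
\end{df}

The function $\nu_x$ is the same for all very generic $x$ in $X$, and we call it $\nu$. We will
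see in section \ref{contact} that, for some constant $c$,
\begin{equation}\label{nu}
c^{-1}d^{p/r}\leq\nu(d)\leq c\,d^{p-r+1}.
\end{equation}
Zariski density means that every $M_x(d)$ is finite. Our first result gives the growth of these
numbers.

\begin{thh}\label{metric}
Assume that $X$ and the $\der_i$ are defined over $\QB$. Let $Y\subseteq X$ be an irreducible
subvariety of dimension $m$ defined over $\QB$, on which the $\der_i$ do not all vanish
identically. There is a set $\EE\subset Y$ of Hausdorff dimension $\leq2m-2$, empty if $m=0$, with
the following property. For every $x$ in $Y\setminus\EE$ and all $\Lambda,\Omega$, there is an
integer $c\geq1$ such that
$$
c^{-1}\nu_x(d)-cd\ \leq\ \log M_x(d)\ \leq\ c\,\nu_x(cd)\log d\qquad\text{for all }d\geq2.
$$
Moreover $\log M_x(d)=O(d^{n_\FF(x)}\log d)$. If $Y=X$, then $V(\FF,x)$ is the closure of the
fibre of $F$ through $x$, and $\log M_x(d)=O(d^{p-r+1}\log d)$.
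\end{thh}

For instance, take any vector field with algebraic coefficients and $p\geq2$. Then for almost
every $x$, the order of growth of $\log M_x(d)$ lies between $d^p$ and $d^p\log d$. The case $m=0$
applies to every algebraic point where the vector field is not zero.

For the second result, $X$ and $\FF$ are arbitrary. Let $A=\ZZ[\xi_1,\dots,\xi_l]$ be a subring of
$\CC$ containing the coefficients of the $\der_i$ and of a system of equations of $X$, and let $R$
be the subring $A[u_1,\dots,u_N]$ of $\OX$. Among the $\xi_i$ and $u_j$, choose a transcendence
basis $z$ of the fraction field of $R$ over $\QQ$. If $k$ is a field, a {\em $k$-point} is a ring
morphism $x:R\to k$, written $g\mapsto g(x)$. It determines a point of $k^N$, and it makes the
$\der_i$ act on the polynomial ring $k[u]$ by specializing their coefficients. The height
$\hgt(P)$ of a non-zero integer polynomial is the logarithm of the sum of the absolute values of
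its coefficients.

\begin{thh}\label{arith}
There exist a non-zero $b\in R$, a finite family $F$ of elements of $R[1/b]$ killed by the
$\der_i$, an integer $C$, and non-zero polynomials $P_d\in\ZZ[z]$, $d\geq2$, with
$$
\deg P_d\leq C\nu(Cd)=O(d^{p-r+1}),\qquad \hgt(P_d)\leq C\nu(Cd)\log d=O(d^{p-r+1}\log d),
$$
which have the following property. Let $k$ be an algebraically closed field of any characteristic,
and $x$ a $k$-point with $P_d(x)\neq0$. Then $b(x)\neq0$, and:
\begin{itemize}
\item the Zariski closure $X_x\subseteq k^N$ of the fibre
$\{x',\ x'|_A=x|_A,\ b(x')\neq0,\ F(x')=F(x)\}$ is irreducible of dimension $p$,
\item a polynomial $f\in k[u]$ of degree $\leq d$ vanishes on $X_x$ if and only if $\der_If(x)=0$
for all $|I|\leq\nu(Cd)$.
\end{itemize}
\end{thh}

We recover theorem \ref{bonnet} by taking the points of $X$ where no $P_d$ vanishes. The control
of the height has the following consequences.

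\begin{cor}\label{primes}
$(1)$ Assume that $X=\CC^n$, that $A\subset\QB$, and that $\FF$ has no non-constant rational first
integral. Let $\mathcal P_d$ be the set of primes $\ell$ such that, for some morphism
$A\to\overline{\mathbb F}_\ell$, the reduction of $\FF$ has a non-constant rational first integral
of degree $\leq d$. Then $\sum_{\ell\in\mathcal P_d}\log\ell=O(d^{n-r+1}\log d)$.

\noindent$(2)$ Let $\delta_0+t\delta_1$ be a pencil of plane polynomial vector fields over $\ZZ$,
one of which has no non-constant rational first integral. The values of $t$ for which there is one
of degree $\leq d$ are algebraic, their number is $O(d^2)$, and the sum of their logarithmic Weil
heights is $O(d^2\log d)$.
\end{cor}

In the last section we show that, for all $p>r\geq1$, the bounds in terms of $p-r+1$ in both
theorems are attained, including the factors $\log d$. We also show that theorem \ref{metric}
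fails for general complex coefficients, and that $\EE$ cannot be taken to be a countable union of
subvarieties. \\

The usual tools for such questions are the minors of the matrix $(\der_Iu^\alpha)$, which are the
extactic polynomials of Pereira \cite{Pe}. For one vector field, they have degree $O(d^{2p})$ and
height $O(d^{2p}\log d)$, where our bounds are $O(d^p)$ and $O(d^p\log d)$. In particular,
Pereira's bound for the number of parameters in corollary \ref{primes}(2) is $O(d^4)$. On the way
to counting zeros, Binyamini \cite{Bi} used these minors to bound polynomials from below on
trajectories of vector fields with algebraic coefficients, under a hypothesis called constructible
orbits. The growth of $M_x(d)$ was determined for exponential curves by Coman and Poletsky
\cite{C-P} in the plane, and by Kadyrov and Lawrence \cite{K-L} in higher dimension. Both the factor
$\log d$ and the role of Liouville numbers appear in their work, and theorem \ref{metric} extends
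the order of their generic upper bounds to all foliations over $\QB$.

The idea of the proof is to replace the determinant by one differential operator $\Delta$ along
$\FF$. Siegel's lemma provides a small $\Delta$ which kills the monomials whose exponents are near
the boundary of a large box, but not all the monomials of the box. (Constructing a functional
rather than a function in this way is familiar in transcendence theory, see \cite{Wa}.) The values
of $\Delta$ on the monomial multiples of $f$ are then exactly the coefficients of a product of two
polynomials, one of which is $f$ written backwards. The lemmas of Gauss and Gelfond bound this
product from below at every place. \\

One natural question is not settled here: if $\FF$ is defined over $\QB$, is there an algebraic
point with $n_\FF(x)=p$? Theorem \ref{metric} measures the density of the leaf of an algebraic
point in $V(\FF,x)$, but it does not give the dimension of this variety.

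\section{The contact order in bounded degree}\label{contact}

In this section we estimate the functions $\nu_x$. By Nagano's theorem \cite{Na}, every point $x$
of $X$ lies on an immersed complex manifold contained in $X$, its leaf, whose tangent spaces are
spanned by the $\der_i$. Hence $\ord_x(f)$ is the vanishing order at $x$ of the restriction of $f$
to the leaf. The variety $V(\FF,x)$ is irreducible, and its ideal is $\{f,\ \ord_x(f)=\infty\}$, in
agreement with \cite[Lemma 2.1]{Bo}.

Let $W$ be the infinite matrix $(\der_Iu^\alpha)$, with rows indexed by words and columns by
monomials. A point $x$ of an irreducible subvariety $Y$ is called {\em typical in $Y$} if every
minor of $W$ which vanishes at $x$ vanishes on $Y$. Very generic points of $Y$ are typical. The
ranks of the finite submatrices of $W(x)$ determine $\nu_x$. They also determine the sets of
coordinates which are algebraically independent on $V(\FF,x)$, since this property means that the
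columns of the monomials in these coordinates are linearly independent. So these data, and hence
$n_\FF(x)$, are the same at all typical points of $Y$.

\begin{lem}\label{point}
If the $\der_i$ do not all vanish at $x$, then $d\leq\nu_x(d)=O(d^{n_\FF(x)})$.
\end{lem}
\dem Some $u_j-u_j(x)$ has contact order $1$, and its $d$-th power gives the lower bound. For the
upper bound we use a theorem of Nesterenko \cite{Ne}: if the trajectory of a polynomial vector
field through a non-singular point has a Zariski closure of dimension $\kappa$, then the polynomials
of degree $\leq d$ which are not zero on it vanish at this point to order $O(d^\kappa)$.

For each $d$, choose $f_d$ of degree $\leq d$ and contact order $\nu_x(d)$. Since $\CC$ is
uncountable, there is a tangent vector to the leaf at $x$ on which none of the initial forms of the
$f_d$ vanishes. It is the value at $x$ of a constant linear combination of the $\der_i$. The
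trajectory of this combination lies in $V(\FF,x)$, and $f_d$ vanishes on it to order exactly
$\nu_x(d)$.
\qed

\begin{lem}\label{generic}
If $x$ is typical in $X$, then $\nu=\nu_x$ satisfies the inequalities (\ref{nu}).
\end{lem}
\dem The leaf of $x$ has dimension $r$, and $V(\FF,x)$ has dimension $p$. Let $H(d)$ be the
dimension of the space of restrictions to $V(\FF,x)$ of the polynomials of degree $\leq d$. It grows
like $d^p$. Such a restriction is determined by its jet of order $\nu(d)$ on the leaf. So
$H(d)\leq\binom{\nu(d)+r}{r}$, which gives the lower bound.

Keep the columns of $W$ of degree $\leq d$, and let $W_j$ be the $\CC(X)$-span of the rows with
$|I|\leq j$. If $W_j=W_{j-1}$, this space is stable under the $\der_i$, so it contains all the rows.
Hence $\dim W_j$ increases strictly for $0\leq j\leq\nu(d)$. These dimensions are also the ranks at
$x$. Therefore, for each $j\leq\nu(d)$, there is a polynomial $f_j$ of degree $\leq d$ with
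$\ord_x(f_j)=j$.

Choose local coordinates $w_1,\dots,w_r$ on the leaf among the $u_i-u_i(x)$. If $g$ is a non-zero
form of degree $d$, then $f_j\,g(w)$ has order $j+d$. So the products $f_jw^\alpha$, for
$0\leq j\leq\nu(d)$ and $|\alpha|=d$, are linearly independent on the leaf. This yields
$$
(\nu(d)+1)\binom{d+r-1}{r-1}\leq H(2d),
$$
and the upper bound follows.
\qed

\section{An auxiliary operator}\label{operator}

In this section we prove the inequality from which both theorems will be derived. We begin with a
standard form of Siegel's lemma. Let $S=\ZZ[v_1,\dots,v_M]$ be a domain of characteristic zero, and
$z=(z_1,\dots,z_m)$ a transcendence basis of its fraction field chosen among the $v_i$. We say that
$g\in S$ {\em has size $(D,H)$} if it is zero or is the value at $v$ of an integer polynomial of
degree $\leq D$ and height $\leq H$.

\begin{lem}\label{siegel}
There is an integer $c_0$, depending only on $S,v,z$, such that the following holds for every
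integer $D\geq1$ and every $H\geq D$.
\begin{itemize}
\item[$(a)$] If $\log h\leq H$, a system of at most $h/c_0$ homogeneous linear equations in $h$
unknowns, with coefficients of size $(D,H)$, has a non-zero solution whose entries have size
$(c_0D,c_0H)$.
\item[$(b)$] If $g\neq0$ has size $(D,H)$, there is $g'$ of size $(c_0D,c_0H)$ such that $gg'$ is a
non-zero element of $\ZZ[z]$ of degree $\leq c_0D$ and height $\leq c_0H$.
\end{itemize}
\end{lem}
\dem Fix a basis $\omega_1=1,\dots,\omega_e$ of the fraction field of $S$ over $\QQ(z)$. Choose a
non-zero $\beta\in\ZZ[z]$ such that multiplication by each $\beta v_i$ has a matrix over $\ZZ[z]$.
If $g$ has size $(D,H)$, the entries of the matrix of $\beta^Dg$ lie in $\ZZ[z]$. They have degree
$\leq c_1D$ and height $\leq H+c_1D$, for an integer $c_1$ independent of $g,D,H$.

For $(a)$, we look for unknowns in $\ZZ[z]$ with partial degrees $\leq D$. They have $h(D+1)^m$
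coefficients in all. Once multiplied by $\beta^D$ and written in the basis $\omega$, each equation
becomes at most $e(c_1+1)^m(D+1)^m$ equations over $\ZZ$, with coefficients bounded by
$\exp(H+c_1D)$. If $c_0\geq2e(c_1+1)^m$, there are at least twice as many unknowns as equations. By
Siegel's lemma (see \cite[2.9.1]{B-G}), there is a non-zero integer solution bounded by
$h(D+1)^m\exp(H+c_1D)$. This gives $(a)$.

For $(b)$, let $T^e+\gamma_1T^{e-1}+\dots+\gamma_e$ be the characteristic polynomial of
$G=\beta^Dg$. The $\gamma_i$ lie in $\ZZ[z]$ and have degree $O(D)$ and height $O(H)$. Moreover
$\gamma_e\neq0$, and $\gamma_e=-G(G^{e-1}+\gamma_1G^{e-2}+\dots+\gamma_{e-1})$.
\qed

Let $Y\subseteq X$ be an irreducible subvariety on which the $\der_i$ do not all vanish identically.
Denote by $\nu_Y$ and $\kappa\geq1$ the values of $\nu_x$ and $n_\FF(x)$ at its typical points, and
choose coordinates $y=(y_1,\dots,y_\kappa)$ among the $u_j$ which are algebraically independent on
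$V(\FF,x)$ at these points. We take for $S$ the image of $R$ in $\mathcal O_Y$, with the $\xi_i$ and
$u_j$ as generators $v$, and we choose $z$ as above.

Let $k$ be either $\CC$, or a field with an ultrametric absolute value, possibly trivial. We denote
by $\|f\|$ the largest absolute value of the coefficients of a polynomial $f$ over $k$. For a
morphism $x:S\to k$, we set $\|x\|=\max(1,|v_1(x)|,\dots,|v_M(x)|)$.

\begin{prop}\label{main}
There exist an integer $C$ and non-zero polynomials $Q_d\in\ZZ[z]$, $d\geq2$, with the following
properties, where $N_d=\nu_Y(Cd)$. We have $\deg Q_d\leq CN_d$ and $\hgt(Q_d)\leq CN_d\log d$. For
every $k$, every $x:S\to k$ and every $f\in k[y]$ of degree $\leq d$,
$$
|Q_d(x)|\;\|f\|\ \leq\ (\vartheta\,\|x\|)^{CN_d}\max_{|I|\leq N_d}|\der_If(x)|,
$$
with $\vartheta=d$ in the complex case and $\vartheta=1$ in the ultrametric case.
\end{prop}
\dem The implied constants below do not depend on $d,k,x,f$. Put $L=2\kappa c_0$, and consider the
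boxes
$$
\Gamma=\{0,\dots,Ld\}^\kappa,\qquad\Gamma_0=\{d,\dots,(L-1)d\}^\kappa .
$$
If $h=(Ld+1)^\kappa$, then $\Gamma\setminus\Gamma_0$ has at most
$2\kappa d(Ld+1)^{\kappa-1}\leq h/c_0$ elements. Set $\mu=\nu_Y(\kappa Ld)$. By lemma \ref{point},
we have $\kappa Ld\leq\mu$ and $\log\mu=O(\log d)$.

At a typical point of $Y$, every non-zero linear combination of the $y^\gamma$, $\gamma\in\Gamma$,
has contact order $\leq\mu$. So there are words $I_1,\dots,I_h$ of length $\leq\mu$ such that
\begin{equation}\label{det}
\det(\der_{I_j}y^\gamma)_{1\leq j\leq h,\ \gamma\in\Gamma}\neq0\quad\text{in }S.
\end{equation}
Write the coefficients of the $\der_i$ as integer polynomials in $v$. When $\der_i$ is applied to an
integer polynomial in $v$ of degree $D$, the degree increases by $O(1)$, and the height by at most
$\log D+O(1)$. Hence $\der_Iy^\gamma$ has size $(O(\mu),O(\mu\log d))$ for $|I|\leq\mu$ and
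$\gamma\in\Gamma$. We call {\em small} the elements of $S$ with a size of this form. The value at $x$
of a small element is bounded by $(\vartheta\|x\|)^{O(\mu)}$.

By lemma \ref{siegel}$(a)$, there are small elements $b_1,\dots,b_h$, not all zero, such that
$$
\phi_\gamma=\sum_{j=1}^hb_j\,\der_{I_j}y^\gamma
$$
is zero in $S$ for all $\gamma\in\Gamma\setminus\Gamma_0$. By (\ref{det}), some $\phi_{\gamma_0}$
with $\gamma_0\in\Gamma_0$ is not zero. It is small, so lemma \ref{siegel}$(b)$ gives a small $g'$
such that $Q_d=g'\phi_{\gamma_0}$ is a non-zero element of $\ZZ[z]$, of degree $O(\mu)$ and height
$O(\mu\log d)$.

Now let $x$ and $f=\sum f_\alpha y^\alpha$ be given. Consider the following linear form on $k[y]$,
and the following polynomial in new variables $T_1,\dots,T_\kappa$:
$$
\Delta(g)=\sum_{j=1}^hb_j(x)\,\der_{I_j}g(x),\qquad
\Phi(T)=\sum_{\gamma\in\Gamma_0}\phi_\gamma(x)\,T^\gamma .
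$$
We claim that
\begin{equation}\label{product}
\Phi(T)\,f(T_1^{-1},\dots,T_\kappa^{-1})=
\sum_{\beta\in\{0,\dots,(L-1)d\}^\kappa}\Delta(y^\beta f)\,T^\beta .
\end{equation}
Indeed the exponents on the left have the form $\beta=\gamma-\alpha$, with $\gamma\in\Gamma_0$ and
$\alpha\in\{0,\dots,d\}^\kappa$, so they lie in the indicated range. For $\beta$ in this range,
every $\alpha+\beta$ belongs to $\Gamma$. Since $\phi_\gamma=0$ on $\Gamma\setminus\Gamma_0$, the
coefficient of $T^\beta$ on the left is
$\sum_\alpha f_\alpha\phi_{\alpha+\beta}(x)=\Delta(y^\beta f)$.

In the ultrametric case, Gauss's lemma says that $\|G_1G_2\|=\|G_1\|\,\|G_2\|$ for all polynomials
$G_1,G_2$. Over $\CC$, Gelfond's lemma says that $\|G_1\|\,\|G_2\|\leq2^\sigma\|G_1G_2\|$, where
$\sigma$ is the sum of the partial degrees of $G_1G_2$ (see \cite[1.6.3 and 1.6.11]{B-G}). We apply
them to (\ref{product}) multiplied by $(T_1\cdots T_\kappa)^d$, and obtain in both cases
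$$
|\phi_{\gamma_0}(x)|\;\|f\|\leq\|\Phi\|\;\|f\|\leq\vartheta^{\kappa Ld}\max_\beta|\Delta(y^\beta f)|.
$$
By the Leibniz rule, $\der_I(y^\beta f)$ is a sum of $2^{|I|}$ terms
$\der_{I'}(y^\beta)\der_{I''}(f)$, where $I',I''$ are complementary subwords of $I$. Therefore
$$
|\Delta(y^\beta f)|\leq(\vartheta\|x\|)^{O(\mu)}\max_{|I|\leq\mu}|\der_If(x)|.
$$
It remains to multiply by $|g'(x)|$ and to choose $C\geq\kappa L$ large enough.
\qed

To pass from polynomials in $y$ to polynomials in all the coordinates, we will take norms.

\begin{lem}\label{norm}
Let $k$ be a field, $g\in k[y]$ a non-zero polynomial, and $O$ a domain which is a free algebra of
finite rank $e$ over $k[y,1/g]$, in the sense of modules. Let $u_1,\dots,u_N\in O$. Assume that $g$
and the entries of the matrices of the $gu_j$ in some basis are polynomials of degree $\leq a$. If
$f(u)\neq0$ in $O$ and $\deg f\leq d$, then the characteristic polynomial
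$T^e+\gamma_1T^{e-1}+\dots+\gamma_e$ of $G=g^df(u)$ has coefficients in $k[y]$ of degree $\leq ead$,
and
\begin{equation}\label{CH}
0\neq\gamma_e=-G\,(G^{e-1}+\gamma_1G^{e-2}+\dots+\gamma_{e-1}).
\end{equation}
\end{lem}
\dem The matrix of $G$ has entries in $k[y]$ of degree $\leq ad$. Its determinant is not zero
because $O$ is a domain. The identity is the Cayley--Hamilton theorem.
\qed

\section{Behaviour of the function $M_x$}

In this section we establish theorem \ref{metric}. We keep the notation of proposition \ref{main}.
The first lemma needs no assumption on the field of definition.

\begin{lem}\label{local}
Let $x$ be typical in $Y$, and let $\Lambda,\Omega$ be given. There is an integer $c$ such that,
for all $d\geq2$ and $d'\geq cd$,
$$
\log M_x(d)\geq c^{-1}\nu_x(d)-cd\qquad\text{and}\qquad|Q_{d'}(x)|\,M_x(d)\leq(d')^{cN_{d'}}.
$$
\end{lem}
\dem Put $Z=V(\FF,x)$. Here the constants may depend on $x,\Lambda,\Omega$. We use the
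Bernstein--Walsh inequality of Sadullaev \cite{Sa}: if $K,K'$ are compact subsets of an irreducible
affine variety, and $K$ has non-empty interior in it, then $\|f\|_{K'}\leq\exp(O(d))\|f\|_K$ for all
$f$ of degree $\leq d$.

Let $f$ have degree $\leq d$, with $\|f\|_\Omega=1$. The chart of $\Lambda$ is defined on a closed
polydisc of some radius $\rho>1$, and $|f|\leq\exp(O(d))$ on its image. If we choose $f$ of contact
order $\nu_x(d)$, the Schwarz lemma gives $\|f\|_\Lambda\leq\rho^{-\nu_x(d)}\exp(O(d))$. This proves
the first inequality.

For the second one, let $f$ be any polynomial of degree $\leq d$ with $\|f\|_\Omega=1$. The map
$y:Z\to\CC^\kappa$ is dominant and generically finite, of some degree $e$. So lemma \ref{norm}
applies to $O=\mathcal O_Z[1/g]$, for some $g$ and some $a\geq1$ independent of $f$. Choose
concentric closed balls $B_1\subset B_3$ in $\CC^\kappa$, of radii $\tau$ and $3\tau$, such that near
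$B_3$ the polynomial $g$ has no zero and $y$ is an unramified covering of degree $e$. Let
$G_1,\dots,G_e$ be the functions on $B_3$ given by $G=g^df$ on the sheets. By the Bernstein--Walsh
inequality there is $c_2$ such that
$$
\|G_i\|_{B_3}\leq\exp(c_2d),\qquad\|G_i\|_{B_1}\geq\exp(-c_2d).
$$
Up to sign, the $\gamma_j$ are the elementary symmetric functions of the $G_i$. They have degree
$O(d)$ and are bounded by $\exp(O(d))$ on $B_3$, hence also on $y(\Lambda)$. So (\ref{CH}) gives
\begin{equation}\label{upper}
\|\gamma_e\|_\Lambda\leq\exp(O(d))\,\|f\|_\Lambda .
\end{equation}
The subharmonic function $\log|G_i|-c_2d$ is non-positive on $B_3$, and it is $\geq-2c_2d$ at some
point of $B_1$. The ball of radius $2\tau$ around this point contains $B_1$ and lies in $B_3$. By the
mean value inequality, the integral of this function over $B_1$ is $\geq-O(d)$. Summing over $i$, we
get $\|\gamma_e\|_{B_1}\geq\exp(-O(d))$, and therefore
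\begin{equation}\label{lower}
\|\gamma_e\|\geq\exp(-O(d)).
\end{equation}
Finally, the $\der_i$ are bounded holomorphic vector fields in the chart of $\Lambda$. If
$|I|=j\geq1$, we apply Cauchy's inequality $j$ times, reducing the radius by $1/j$ each time. This
gives $|\der_I\gamma_e(x)|\leq(c_3j)^j\|\gamma_e\|_\Lambda$. For $d'\geq ead$ we can apply
proposition \ref{main} to $\gamma_e$. Since $\log N_{d'}=O(\log d')$, we find
$$
|Q_{d'}(x)|\;\|\gamma_e\|\leq(d')^{O(N_{d'})}\|\gamma_e\|_\Lambda .
$$
We conclude with (\ref{upper}), (\ref{lower}) and the inequality $d\leq N_{d'}$.
\qed

\begin{lem}\label{hausdorff}
Let $m\geq1$. For each power $d\geq2$ of $2$, let $Q_d\in\ZZ[z_1,\dots,z_m]$ be a non-zero
polynomial of degree $\leq D_d$, where $1\leq D_d=O(d^\kappa)$. For every $w\in\CC^m$ outside a set
of Hausdorff dimension $\leq2m-2$, there is $\lambda$ such that $|Q_d(w)|\geq d^{-\lambda D_d}$ for
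all these $d$.
\end{lem}
\dem It is enough to work in a fixed ball. Suppose that $|Q_d(w)|\leq\eta^{D_d}$, with
$0<\eta\leq1/2$. By Parseval's formula, there is $w'$ on the unit torus with $|Q_d(w')|\geq1$. The
polynomial $t\mapsto Q_d(w+t(w'-w))$ has at most $D_d$ roots $t_i$, and
$$
\prod_i\frac{|t_i|}{|1-t_i|}=\frac{|Q_d(w)|}{|Q_d(w')|}\leq\eta^{D_d}.
$$
So one root satisfies $|t_i|\leq\eta|1-t_i|$, hence $|t_i|\leq2\eta$. Thus $w$ is at distance
$O(\eta)$ from the hypersurface $Q_d=0$.

This hypersurface has volume $O(D_d)$ in a fixed ball. By Lelong's inequality, its volume in a ball
of radius $\eta$ centred on it is at least a constant times $\eta^{2m-2}$ (see \cite{Ch}). Taking a
maximal $\eta$-separated subset, we see that the points $w$ above are covered by
$O(D_d\,\eta^{2-2m})$ balls of radius $O(\eta)$.

Fix an integer $\lambda\geq1$, and put $\eta=d^{-\lambda}$ and $\sigma=2m-2+(\kappa+1)/\lambda$. The
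sum of the $\sigma$-th powers of the radii is $O(1/d)$, which is summable over the powers of $2$.
Hence the set $E_\lambda$ of points where $|Q_d(w)|\leq d^{-\lambda D_d}$ infinitely often has
dimension $\leq\sigma$. We exclude the intersection of all the $E_\lambda$ and the zeros of all the
$Q_d$. At any other point, the required inequality holds for some $\lambda$ and all but finitely
many $d$, and then for all $d$ after increasing $\lambda$.
\qed

\noindent{\it Proof of theorem \ref{metric}}: We choose $A\subset\QB$. Since $Y$ is defined over
$\QB$, the basis $z$ of section \ref{operator} consists of $m=\dim Y$ coordinates, and
$z:Y\to\CC^m$ is a local biholomorphism outside a proper subvariety $Y'$. If $m\geq1$, let $\EE$ be
the union of $Y'$, of the non-typical points, and of the preimage of the set excluded in lemma
\ref{hausdorff} for $D_d=CN_d$. Lemma \ref{point} ensures that $D_d=O(d^\kappa)$, so $\EE$ has
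dimension $\leq2m-2$. If $m=0$, the point $Y$ is typical, the $Q_d$ are non-zero integers, and we
take $\EE$ empty.

In both cases, for $x\notin\EE$, we have $|Q_{d'}(x)|\geq(d')^{-O(N_{d'})}$ when $d'$ is a power of
$2$. Lemma \ref{local}, applied to the power of $2$ such that $cd\leq d'<2cd$, gives the two
inequalities of the theorem with a larger $c$. The last assertions follow from lemmas \ref{point}
and \ref{generic}. For $Y=X$, we add to $\EE$ the countably many subvarieties excluded in theorem
\ref{bonnet}.
\qed

\section{Proof of theorem \ref{arith}}

In this section $Y=X$, so that $S=R$. Let $K$ be the fraction field of $R$, and $K_0$ the subfield
of elements killed by all the $\der_i$. It contains $A$. It is finitely generated, being a subfield
of $K$. It is algebraically closed in $K$, as one sees by differentiating a minimal polynomial. We
first relate it to $p$ by the classical Wronskian argument.

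\begin{lem}\label{wronskian}
Let $x$ be typical in $X$. A set of coordinates is algebraically independent over $K_0$ if and only
if it is algebraically independent on $V(\FF,x)$. In particular $K$ is a finite extension of
$K_0(y_1,\dots,y_p)$.
\end{lem}
\dem It suffices to show that finitely many monomials $u^\alpha$ are linearly dependent over $K_0$
if and only if their columns in $W$ are linearly dependent over $K$. A relation over $K_0$ is
preserved by every $\der_I$, which gives one implication. Conversely, consider the vectors
$(c_\alpha)$ over $K$ such that $\sum c_\alpha\der_Iu^\alpha=0$ for all $I$. By differentiating these
relations, we see that they form a space stable under the $\der_i$. If it is not zero, take a non-zero
vector with minimal support and with one entry equal to $1$. Its derivatives have smaller support,
so they vanish. Its entries thus lie in $K_0$, and the empty word gives the relation we want.
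\qed

\noindent{\it Proof of theorem \ref{arith}}: Choose a finite family $F$ in $K_0$ such that
$B=A[F]$ has fraction field $K_0$. By lemma \ref{wronskian}, $B[y]$ is a polynomial ring, and there
is a non-zero $g\in B[y]$ such that $R'=R[F,1/g]$ is a free module of finite rank $e$ over
$B[y,1/g]$. Since $K_0$ has characteristic zero and is algebraically closed in $K$, the generic fibre
of $\operatorname{Spec}R'\to\operatorname{Spec}B$ is geometrically integral. The same then holds for
all fibres over a non-empty open set (see \cite[9.7.7]{Gr}). After multiplying $g$ by a non-zero
element of $B$, we may assume that all non-empty geometric fibres are integral. After replacing $g$
by a power, we may assume that the matrices of the $gu_j$ have entries in $B[y]$. Let $a\geq1$ bound
the degrees in $y$ of these entries and of $g$.

Choose a non-zero $b\in R$ with $R'\subseteq R[1/b]$. By lemma \ref{siegel}$(b)$, the ideal $bR$
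contains a non-zero $\widetilde b\in\ZZ[z]$. We set
$$
P_d=\widetilde b\;Q_{ead}.
$$
The bounds on the degree and the height follow from proposition \ref{main} and lemma \ref{generic},
after increasing $C$.

Let $x$ be a $k$-point with $P_d(x)\neq0$. Then $b(x)\neq0$, so $x$ extends to $R'$. The algebra
$O=R'\otimes_{B,x}k$ is a domain, free of rank $e$ over $k[y,1/g]$, where $g$ is specialized by $x$.
In particular it has dimension $p$. The fibre in the statement is the set of $k$-points of the
$k$-algebra $O[1/b]$, which is generated by the $u_j$ and $1/b$. So $X_x$ is irreducible of dimension
$p$, and its ideal is the kernel of $k[u]\to O$.

The $\der_i$ preserve $R'$ and are $B$-linear, so they act on $O$, compatibly with their action on
$k[u]$. If $f$ vanishes on $X_x$, it follows that all the $\der_If(x)$ are zero. Conversely, let $f$
have degree $\leq d$ and be non-zero in $O$. Lemma \ref{norm} gives a non-zero $\gamma_e\in k[y]$ of
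degree $\leq ead$ which lies in $fO$. We apply proposition \ref{main} with the trivial absolute
value. Since $Q_{ead}(x)\neq0$, we have $\der_I\gamma_e(x)\neq0$ for some word of length
$\leq N_{ead}$. By the Leibniz rule, $\der_{I'}f(x)\neq0$ for a subword $I'$ of $I$. The theorem
follows, after increasing $C$ once more.
\qed

\noindent{\it Proof of corollary \ref{primes}}: Over any field, let $f_1/f_2$ be a non-constant first
integral, with $f_1,f_2$ of degree $\leq d$. If $f_2(x)\neq0$, the polynomial
$f=f_2(x)f_1-f_1(x)f_2$ is not zero. It is the product of $f_2$ and of a first integral vanishing at
$x$, so $\der_If(x)=0$ for all $I$.

In case $(1)$, we have $p=n$ and $z=(u_1,\dots,u_n)$. If $P_d(x)\neq0$, then $X_x=k^n$, and no such
$f$ can exist. So for $\ell\in\mathcal P_d$, the polynomial $P_d$ vanishes on a dense open subset of
$\overline{\mathbb F}_\ell^{\,n}$. Hence $\ell$ divides all its coefficients, and
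$\sum_{\ell\in\mathcal P_d}\log\ell\leq\hgt(P_d)$.

In case $(2)$, we view the pencil as one vector field on $\CC^3$, with coordinates $(t,u_1,u_2)$ and
$A=\ZZ$. Here $r=1$. The function $t$ is a first integral, and by theorem \ref{bonnet} some leaf is
dense in a plane, so $p=2$. If $P_d(x)\neq0$, then $t-t(x)$ vanishes on $X_x$, which is therefore the
plane $t=t(x)$. As above, $P_d$ vanishes on the plane $t=t_0$ whenever $\delta_0+t_0\delta_1$ has a
non-constant first integral of degree $\leq d$. So all these $t_0$ are roots of a non-zero
coefficient $P\in\ZZ[t]$ of $P_d$. Their number is at most $\deg P_d$. The sum of their heights is at
most the logarithm of the Mahler measure of $P$, hence at most $\hgt(P_d)$.
\qed

\section{An example}

We finish by testing the results on a higher dimensional version of the example of \cite{Bo}. The
metric computations for exponential curves are of the kind found in \cite{C-P} and \cite{K-L}. Let
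$p>r\geq1$, and put $q=p-r+1\geq2$. On the affine space with coordinates
$\lambda_1,\dots,\lambda_q$, $y_1,\dots,y_q$, $w_1,\dots,w_{r-1}$, consider the foliation of rank $r$
spanned by the commuting vector fields
$$
\sum_{i=1}^q\lambda_iy_i\frac{\der}{\der y_i},\qquad
\frac{\der}{\der w_1},\ \dots,\ \frac{\der}{\der w_{r-1}} .
$$
On the leaf of $x$, the $\lambda_i$ are constant, the $w_j$ are free, and
$y_i=y_i(x)\exp(\lambda_it)$ with $t\in\CC$. Suppose that the $\lambda_i(x)$ are linearly independent
over $\QQ$ and that no $y_i(x)$ is zero. Since exponentials with distinct frequencies are linearly
independent, $V(\FF,x)$ is the affine space $\lambda=\lambda(x)$, which has dimension $p$. On a
plaque, $|t|$ is bounded by some $\rho$.

\begin{itemize}
\item {\em The bound for $M_x$ is optimal.} Let $x$ be as above and $h=\binom{d+q}{q}$. There is
$f\in\CC[y]$ of degree $\leq d$, with $\|f\|=1$, whose restriction to the leaf vanishes to order
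$\geq h-1$ at $t=0$. On the circle $|t|=h/d$, this restriction is bounded by $\exp(O(h))$. For large
$d$, the Schwarz lemma gives $\|f\|_\Lambda\leq(\rho d/h)^{h-1}\exp(O(h))$, whereas
$\|f\|_\Omega\geq\exp(-O(d))$. Therefore
$$
\log M_x(d)\geq\left(\frac{q-1}{q!}+o(1)\right)d^{\,p-r+1}\log d .
$$

\item {\em The degree and the height of $P_d$ are optimal.} Take $A=\ZZ$, and let $P_d$ be any
non-zero integer polynomial with the property of theorem \ref{arith}. If $x$ is a complex point with
$P_d(x)\neq0$, then $X_x$ is the space $\lambda=\lambda(x)$, because the $\lambda_i-\lambda_i(x)$
vanish on it. Let $\alpha\in\mathbb N^q$ be primitive, with $|\alpha|\leq d$. When
$\sum\alpha_i\lambda_i(x)=0$, the polynomial $y^\alpha-y^\alpha(x)$ vanishes on the leaf of $x$ but
not on this space, so $P_d(x)=0$. Thus $P_d$ is divisible over $\ZZ$ by the product of all the forms
$\sum\alpha_i\lambda_i$. For large $d$, at least $c^{-1}d^q$ of them satisfy $|\alpha|\geq d/2$, and
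each of these has Mahler measure $\geq\max\alpha_i\geq d/2q$. The Mahler measure is multiplicative,
it is $\geq1$ on non-zero integer polynomials, and its logarithm is at most the height. Hence
$$
\deg P_d\geq c^{-1}d^{\,p-r+1},\qquad\hgt(P_d)\geq c^{-1}d^{\,p-r+1}\log(d/2q).
$$
The same hyperplanes show that the dimension $2n-2$ in the case $Y=X$ of theorem \ref{metric} cannot
be lowered.

\item {\em Very generic points can be exceptional in theorem \ref{metric}.} Take $q=2$, $r=1$, and a
point $x$ as above with $\lambda_2=\theta\lambda_1$, where $0<\theta<1$ is irrational. Let $j$ be the
integer nearest to $d\theta$. The polynomial $(y_2/y_2(x))^d-(y_1/y_1(x))^j$ is bounded on $\Lambda$
by $\exp(O(d))\,|d\theta-j|$. So $M_x(d)\geq\exp(-O(d))/|d\theta-j|$, which exceeds any prescribed
function of $d$ infinitely often for uncountably many Liouville numbers $\theta$. Hence $\EE$ lies in
no countable union of proper subvarieties. For such a $\theta$, the vector field
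$y_1\der/\der y_1+\theta y_2\der/\der y_2$ on $\CC^2$ violates the upper bound at every point off the
axes, so the hypothesis on the coefficients cannot be dropped.

\item {\em The exponent in corollary \ref{primes}$(1)$ is optimal.} Fix $\lambda_i=2^{(i-1)/q}$. We
get a foliation on $\CC^p$ with no non-constant rational first integral. By Chebotarev's theorem,
there is a morphism $\ZZ[2^{1/q}]\to\mathbb F_\ell$ for a set of primes of positive density. For such
a prime, the pigeonhole principle gives a non-zero $\alpha\in\ZZ^q$ with $|\alpha_i|\leq\ell^{1/q}$
and $\sum\alpha_i\lambda_i=0$ in $\mathbb F_\ell$. Then $y^\alpha$ is a first integral of degree
$\leq q\ell^{1/q}$. So $\sum_{\ell\in\mathcal P_d}\log\ell\geq c^{-1}d^{\,p-r+1}$ for large $d$, which
matches the corollary up to the factor $\log d$.
\end{itemize}

\begin{thebibliography}{G-M}

\bibitem[Bi]{Bi} G.Binyamini {\it Zero counting and invariant sets of differential equations},
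Int. Math. Res. Not. (2019).

\bibitem[B-G]{B-G} E.Bombieri, W.Gubler {\it Heights in Diophantine geometry}, Cambridge University
Press (2006).

\bibitem[Bo]{Bo} P.Bonnet {\it Minimal invariant varieties and first integrals for algebraic
foliations}, Bull. Braz. Math. Soc. 37 (2006), arXiv:math/0602274.

\bibitem[Ch]{Ch} E.M.Chirka {\it Complex analytic sets}, Kluwer, Dordrecht (1989).

\bibitem[C-P]{C-P} D.Coman, E.A.Poletsky {\it Polynomial estimates, exponential curves and
Diophantine approximation}, Math. Res. Lett. 17 (2010).

\bibitem[G-M]{G-M} X.Gomez-Mont {\it Integrals for holomorphic foliations with singularities having
all leaves compact}, Ann. Inst. Fourier 39, pp. 451-458 (1989).

\bibitem[Gr]{Gr} A.Grothendieck {\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme
partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem[K-L]{K-L} S.Kadyrov, M.Lawrence {\it Bernstein--Walsh inequalities in higher dimensions over
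exponential curves}, Constr. Approx. 44 (2016).

\bibitem[Na]{Na} T.Nagano {\it Linear differential systems with singularities and an application to
transitive Lie algebras}, J. Math. Soc. Japan 18, pp. 398-404 (1966).

\bibitem[Ne]{Ne} Yu.V.Nesterenko {\it Estimates for the number of zeros of certain functions}, in New
advances in transcendence theory, Cambridge University Press, pp. 263-269 (1988).

\bibitem[Pe]{Pe} J.V.Pereira {\it Vector fields, invariant varieties and linear systems}, Ann. Inst.
Fourier 51, pp. 1385-1405 (2001).

\bibitem[Sa]{Sa} A.Sadullaev {\it An estimate for polynomials on analytic sets}, Math. USSR Izv. 20,
pp. 493-502 (1983).

\bibitem[Wa]{Wa} M.Waldschmidt {\it Fonctions auxiliaires et fonctionnelles analytiques I, II},
J. Analyse Math. 56 (1991).

\end{thebibliography}
\end{document}
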